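\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\Gin}{\mathsf{Gin}}
\newcommand{\Law}{\mathsf{Law}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Tr}{Tr}

\title{\large\bf ISDE WITH LOGARITHMIC INTERACTION IN THE PLANE\\ AND THE LOWEST LANDAU LEVEL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study infinitely many Brownian particles in the plane with logarithmic repulsion. This system of stochastic equations has previously been solved only from a non-explicit set of configurations of full equilibrium measure. For every inverse temperature $\beta>0$, we construct solutions from every configuration of finite energy density for which the principal value defining the drift exists. For $\beta=2$ we prove that all solutions satisfying a natural energy inequality relax to the Ginibre point process, on average over the place of observation. Translation-invariant solutions converge to it without any averaging. We also show that the Ginibre process is the only translation-invariant Gibbs state of its density at $\beta=2$. The first part of the argument is an asymptotically sharp local energy inequality. The second part interprets the entropy production as the kinetic energy of fermions in a magnetic field and applies the exclusion principle.
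\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Constructing an infinite system of interacting Brownian particles from a prescribed initial configuration is an old problem of non-equilibrium statistical mechanics. For smooth potentials of finite range it was solved, in dimension at most four, by Fritz \cite{Fritz}, following Lang's work in equilibrium \cite{Lang}. The logarithmic potential is singular and has infinite range, and the corresponding infinite-dimensional stochastic differential equations (ISDE) fall outside this theory.

On the line there has been much progress. Tsai \cite{Tsai} solved the Dyson ISDE from an explicit class of configurations. Assiotis and Mirsajjadi \cite{AM} solved a hard-edge ISDE from every configuration for which its drift is defined, and proved convergence to equilibrium from all of them. See \cite{AM2,AL} for further developments. The proofs in \cite{Tsai} and \cite{AM} rest on the ordering of the particles and, in the second case, on exact solvability. One of the problems posed in \cite{AM} is to reach other models by more robust arguments.

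In the plane the logarithm is the Coulomb potential. The resulting ISDE is the dynamical version of the two-dimensional one-component plasma, and for $\beta=2$ its equilibrium is the Ginibre point process. There is no ordering, the interaction is not convex, and the dynamics are not known to be solvable for any $\beta$. Solutions have been constructed for almost every equilibrium configuration \cite{Osada,OT,OO}. To our knowledge, none has been constructed from any explicit configuration, even a lattice.

This paper proves planar counterparts of two main results of \cite{AM}: existence from explicit initial conditions, and convergence to equilibrium.

\subsection{Main results}

We identify $\mathbb{R}^2$ with $\C$, and a locally finite set $X$ with its counting measure. We write $B_r$ for the disc of radius $r$ about the origin. Fix a smooth radial probability density $\eta$ supported in $B_{1/2}$, and put
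\[
\eta_r=r^{-2}\eta(\cdot/r),\qquad K(z)=\frac{z}{|z|^2},\qquad k_r=K-\eta_r*K .
\]
By Newton's theorem, $k_r$ is $K$ times a smooth radial cutoff that vanishes outside $B_{r/2}$. With independent standard planar Brownian motions $w_i$, the ISDE is
\begin{equation}\label{ISDE}
\dd x_i=\dd w_i+\frac{\beta}{2}F_i\,\dd t,\qquad F_i=\lim_{r\to\infty}\sum_{j\ne i}k_r(x_i-x_j),\qquad i\in\mathbb{N}.
\end{equation}
We write $X_t=\{x_i(t)\}$. We work at density $1/\pi$; other densities follow by scaling.

A \emph{field} of $X$ is a locally integrable vector field $E$ with $\curl E=0$ and $\dv E=2\pi(X-1/\pi)$. The mean value property gives
\begin{equation}\label{pv}
E-\eta_r*E=\sum_{x\in X}k_r(\cdot-x).
\end{equation}
Let $\sE=\eta*E$, and let $\sg=g-g*\eta*\eta$ with $g=-\log|\cdot|$. The function $\sg$ is non-negative, is supported in $B_1$, and differs from $g$ by a smooth function. The \emph{regular part} of $E$ at $x_i\in X$ is
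\begin{equation}\label{force}
F_i=-\sum_{j\neq i}\nabla\sg(x_i-x_j)+\eta*\sE(x_i).
\end{equation}
It agrees with the principal value in \eqref{ISDE} when $\eta_r*E\to0$ locally. For a weight $\vartheta\ge0$, define the energy
\[
W[\vartheta]=\frac12\sum_{i\ne j}\vartheta(x_i)\,\sg(x_i-x_j)+\frac1{4\pi}\int\vartheta|\sE|^2 .
\]
From now on $\vartheta$ is smooth and radially non-increasing, equals $1$ on $B_1$ and vanishes outside $B_2$. We put $\vartheta_R=\vartheta(\cdot/R)$.

\begin{defn}
The space $\mathcal{X}$ consists of the configurations having a field with
\[
\sup_{R\ge1}R^{-2}W[\vartheta_R]<\infty\qquad\text{and}\qquad\lim_{r\to\infty}\eta_r*E(0)=0 .
\]
\end{defn}

This field is necessarily the principal value. So $\mathcal X$ is the set of configurations of finite energy density for which the drift is defined. It contains every periodic configuration of density $1/\pi$, and it is stable under adding or removing finitely many points. It also contains almost every sample of a stationary process of intensity $1/\pi$ with finite Coulomb energy.

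\begin{defn}
A weak solution of \eqref{ISDE} is \emph{dissipative} if almost surely $X_t\in\mathcal X$ for all $t$, and there is a constant $\kappa$ such that almost surely, for every $T$,
\begin{equation}\label{diss}
\limsup_{R=2^k\to\infty}\ \sup_{t\le T}\left[\frac{\pi}{\int\vartheta_R}\left(W_t[\vartheta_R]+\frac\beta2\int_0^t\sum_i\vartheta_R(x_i)|F_i|^2\,\dd s\right)-t\right]\le\kappa .
\end{equation}
\end{defn}

This is the energy balance per particle that It\^o's formula gives in a finite system. It excludes collisions. Our first result is the following.

\begin{thm}\label{T1}
For every $\beta>0$ and every $X\in\mathcal X$, the ISDE \eqref{ISDE} has a dissipative solution starting from $X$. It is a limit in law of finite periodic systems.
\end{thm}

We turn to the long-time behaviour. Let $\Gin$ be the law of the Ginibre process, the determinantal process with kernel
\[
\Pi(z,w)=\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}.
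\]

\begin{thm}\label{T2}
Let $\beta=2$, and consider any dissipative solution starting from any $X\in\mathcal X$. For every bounded, vaguely continuous function $\Phi$ of the points in a bounded set,
\[
\sup_{T>0}\ \limsup_{R\to\infty}\ \frac1{|B_R|}\int_{B_R}\int_0^T\big|\E\,\Phi(X_t-y)-\Gin(\Phi)\big|^3\,\dd t\,\dd y<\infty .
\]
\end{thm}

Thus, for each $\delta>0$, the average over $y$ of the total time during which the error exceeds $\delta$ is $O(\delta^{-3})$. For translation-invariant solutions no averaging is needed.

\begin{defn}\label{DefHom}
Consider a standard filtered probability space with a measure-preserving action $(\theta_y)_{y\in\C}$ that preserves each $\F_t$. A \emph{homogeneous solution} is a translation-covariant, adapted family of paths $x_i$, independent Brownian motions $w_i$, and fields $E_t$ of $X_t$ (for a.e.\ $t$), with $\F_0$-measurable labels. It satisfies $\dd x_i=\dd w_i+\frac\beta2F_i\dd t$ with $F_i$ given by \eqref{force}. Moreover, for some $\kappa$ and all $T$,
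\begin{equation}\label{hom}
\int_0^T\E\,W_t[\vartheta]\,\dd t+\sup_{t\le T}\E\,X_t(B_1)^2<\infty,\qquad
\frac\beta2\int_0^T\E^0|F|^2\,\dd t\le T+\kappa .
\end{equation}
Here $\E^0G=\pi\,\E\sum_{x_i(0)\in[0,1]^2}G_i$ is the Palm expectation.
\end{defn}

Let $\mathsf d_r(t)$ be the total variation distance between the restrictions to $B_r$ of $\Law(X_t\mid\F_0)$ and $\Gin$.

\begin{thm}\label{T3}
Let $\beta=2$. For every homogeneous solution, $\Law(X_t\mid\F_0)\to\Gin$ weakly, in probability, as $t\to\infty$. Moreover,
\[
\int_0^\infty\E\,\mathsf d_r(t)^3\,\dd t\le C(1+r^2),
\]
where $C$ depends only on $\kappa$ and $\sup_{t\le1}\E X_t(B_1)^2$.
\end{thm}

\begin{cor}\label{Cor}
Let $\beta=2$. From every periodic configuration of density $1/\pi$, the ISDE \eqref{ISDE} has a weak solution with $\Law(X_t)\to\Gin$ as $t\to\infty$.
\end{cor}

The method also gives uniqueness for the canonical Dobrushin--Lanford--Ruelle (DLR) equations at $\beta=2$, with no energy or moment assumption.

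\begin{thm}\label{T4}
Let $X$ be a translation-invariant point process of intensity $1/\pi$. Suppose that for every disc $B$, given $X\setminus B$ and $X(B)=n$, the points in $B$ have density proportional to
\[
\prod_{i<j}|x_i-x_j|^2\prod_ie^{-|x_i|^2+2u(x_i)}
\]
for some harmonic function $u$ on $B$, which may depend on the conditioning. Then $\Law(X)=\Gin$.
\end{thm}

\subsection{Strategy of proof}

\textbf{(a) The local energy inequality.} Differentiating $W[\vartheta_R]$ along the dynamics produces the dissipation and a non-local commutator. The commutator decays only like $|z|^{-2}$, so it cannot be summed absolutely over the particles. We split it at scale $R^{1/3}$. The near part is small in $L^2$. Against the far part, the Coulomb force is the divergence of a stress tensor plus a linear term, and the linear term is controlled by orthogonality. All errors are $O(R^{11/6})$, so the inequality closes and has the sharp constant.

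\textbf{(b) Entropy production.} We follow the particles that start in a large square and compare their entropy at two times. Because the constant in (a) is sharp, the terms that grow linearly in time cancel. It follows that the Fisher information per particle, relative to the Coulomb interaction, is integrable over $[1,\infty)$. This holds for all $\beta$.

\textbf{(c) The exclusion principle.} Take the square root of the conditional density of the points in a disc, and multiply it by the phase of the Vandermonde determinant. This gives a fermionic wave function. For $\beta=2$, its kinetic energy above the lowest Landau level is a constant multiple of the Fisher information. The lowest level holds at most $1/\pi$ particles per unit area, which is exactly our density. Small Fisher information therefore forces the level to be almost full, and the full level is the Ginibre process.

\subsection{Previous approaches}

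\textbf{(1)} Osada \cite{Osada} solved the Ginibre ISDE using Dirichlet forms. Osada and Tanemura \cite{OT} obtained strong solutions and a conditional uniqueness theorem, and H.~Osada and S.~Osada \cite{OO} treated Coulomb gases at general temperature and dimension. Suzuki \cite{Suzuki} proved ergodicity in equilibrium. These results concern initial conditions that are typical for equilibrium.

\textbf{(2)} Localised energy estimates are the basis of \cite{Fritz}. Our treatment of the far field is modelled on the treatment of the pressure for Navier--Stokes flows of infinite energy \cite{LR}. The electric formulation and the stress tensor are used as in \cite{SS,Serfaty}. Close pairs are controlled by Melnikov's curvature identity \cite{Melnikov}. Using the free energy per volume as a Lyapunov function goes back to Holley \cite{Holley}.

\textbf{(3)} The link between the plasma and the lowest Landau level is due to Laughlin \cite{Laughlin}; see \cite{LRY} for the associated density bounds. The DLR equations in the plane are studied in \cite{Leble}. Their uniqueness on the line was proved recently, by other methods, in \cite{A,CL}.

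\subsection{Open problems}

\begin{enumerate}
\item \textbf{Uniqueness.} We do not prove that dissipative solutions are unique. Theorems \ref{T2} and \ref{T3} do not need this.
\item \textbf{Convergence at a fixed location.} For general non-periodic $X$ we do not know how to remove the average over $y$ in Theorem \ref{T2}.
\item \textbf{Other temperatures.} Proposition \ref{entropy} holds for all $\beta$, but identifying the limit uses $\beta=2$.
\end{enumerate}

\paragraph{Organisation of the paper} Section \ref{S2} proves the local energy estimates for finite systems, and Section \ref{S3} proves Theorem \ref{T1}. Section \ref{S4} contains the fermionic argument and the proof of Theorem \ref{T4}. Section \ref{S5} proves the remaining results.

\section{Properties of the finite-dimensional diffusions}\label{S2}

\subsection{Well-posedness}

Consider $N$ particles on $\T=\C/L(\mathbb Z+\mathrm i\mathbb Z)$, with $L$ large and $\rho=N/L^2\in[1/4,1/2]$. On $\T$, $|z|$ denotes the distance to the origin, and we set $\vartheta_R\equiv1$ when $R>L/100$.

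Let $K_\T$ be the curl-free field of mean zero with divergence $2\pi(\delta_0-L^{-2})$. By scaling, $|\nabla^mK_\T(z)|\lesssim|z|^{-1-m}$. Given a constant $c_0$ and $x\in\C^N$, put
\begin{equation}\label{torusE}
E=\sum_jK_\T(\cdot-x_j)+c_0-2\pi L^{-2}\sum_jx_j .
\end{equation}
Define $\sE$, $F_i$ and $W$ as before. Identity \eqref{pv} still holds, and $\eta*X=\rho+\frac1{2\pi}\dv\sE$.

Let $P$ be the orthogonal projection of $L^2(\T;\mathbb R^2)$ onto curl-free fields, constants included. The last term of \eqref{torusE} is chosen so that the derivative of $\sE$ with respect to $x_i$, in the direction $e$, is
\begin{equation}\label{dE}
-2\pi P\big(e\,\eta(\cdot-x_i)\big).
\end{equation}
The bounds on $K_\T$ give $|\nabla^mP(e\eta_r)(z)|\lesssim(r+|z|)^{-2-m}$ for $|e|=1$.

The finite system is $\dd x_i=\dd w_i+\frac\beta2F_i\dd t$. We have $\nabla_iW[1]=-F_i$ and $\Delta_iW[1]=2\pi(\rho+L^{-2})$. Hence
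\begin{equation}\label{global}
W_t[1]+\frac\beta2\int_0^t\sum_i|F_i|^2\dd s-\pi N(\rho+L^{-2})t
\end{equation}
is a local martingale with bracket $\int_0^t\sum_i|F_i|^2\dd s$. The drift is bounded and Lipschitz on sublevel sets of $W[1]\geq0$. So the solution exists for all time and has no collisions.

\subsection{Two deterministic estimates}

Tile $\T$ by squares $\square$ of side comparable to one. Let $\square^*$ be the $10$-neighbourhood of $\square$, and let $m_\square=1+\|\sE\|_{L^2(\square^*)}$. Testing $\eta*X=\rho+\frac1{2\pi}\dv\sE$ against a bump function shows that $O(m_\square)$ particles lie within distance $5$ of $\square$.

\begin{lem}\label{stress}
For every smooth vector field $v$ on $\T$,
\[
\Big|\sum_iv(x_i)\cdot F_i-\rho\int v\cdot\sE\Big|\lesssim\sum_\square m_\square^2\sup_{\square^*}|\nabla v| .
\]
\end{lem}

\begin{proof}
Insert \eqref{force}. Since $\nabla\sg$ is odd, the pair part equals
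\[
-\frac12\sum_{i\ne j}\big(v(x_i)-v(x_j)\big)\cdot\nabla\sg(x_i-x_j).
\]
This satisfies the stated bound, because $|z||\nabla\sg(z)|$ is bounded. At the same cost we may replace $v(x_i)$ by $v(z)$ in $\sum_iv(x_i)\cdot\int\eta(z-x_i)\sE(z)\dd z$. What remains is
\[
\int v\cdot\sE\,(\eta*X)=\rho\int v\cdot\sE+\frac1{2\pi}\int v\cdot\sE\,\dv\sE .
\]
As $\sE$ is curl-free, $\sE\dv\sE=\dv(\sE\otimes\sE-\frac12|\sE|^2\mathrm{Id})$. Integrate by parts.
\end{proof}

For the rest of this section, $R\le L/100$ is larger than an absolute constant, and we assume
\begin{equation}\label{HR}
W[\vartheta_r]\le\mathfrak m r^2\qquad\text{for all }r\ge R .
\end{equation}
Implicit constants may depend on $\mathfrak m$, but not on $R$ or $L$. Put
\[
U_i=\sum_{j\ne i}\sg(x_i-x_j),\qquad D=\sum_{x_i\in B_{4R}}|F_i|^2 .
\]
By \eqref{HR}, we have $\sum_{\square\subset B_r}m_\square^2\lesssim r^2$ for $r\ge R$. Also $m_\square\lesssim R$ on $B_{10R}$, and $\sum_{x_i\in B_{3R}}U_i\lesssim R^2$.

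\begin{lem}\label{pairs}
We have $\sum_{x_i\in B_{3R}}U_i^2\lesssim R^3\log R+RD$.
\end{lem}

\begin{proof}
Fix $x_i\in B_{3R}$, and let $\delta$ be the distance to its nearest neighbour. We may assume $\delta<1$, since otherwise $U_i=0$. There are $O(R)$ particles within distance $3$ of $x_i$. So some circle centred at $x_i$, of radius in $[1,2]$, is at distance $\gtrsim1/R$ from all particles.

Let $S$ index the particles inside this circle. By \eqref{force}, for $k\in S$,
\[
F_k=\sum_{l\in S\setminus k}K(x_k-x_l)+O(R^2).
\]
Melnikov's identity \cite{Melnikov} says that for distinct points $z_1,z_2,z_3$, the sum over all permutations of $\big((z_1-z_2)\overline{(z_1-z_3)}\big)^{-1}$ is the squared curvature of the circle through them. In particular it is non-negative. Expanding the square therefore gives
\[
\delta^{-2}\le\sum_{k\in S}\Big|\sum_{l\in S\setminus k}K(x_k-x_l)\Big|^2\lesssim D+R^5 .
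\]
Hence $U_i\lesssim R\log(R+D)\lesssim R\log R+D/R$. Multiply by $\sum_iU_i\lesssim R^2$.
\end{proof}

\subsection{The local energy inequality}

\begin{prop}\label{local}
Under \eqref{HR}, the function $W=W[\vartheta_R]$ satisfies
\begin{align}
\Big|\sum_iF_i\cdot\nabla_iW+\sum_i\vartheta_R(x_i)|F_i|^2\Big|&\lesssim R^{-1/6}(R^2+D),\label{L1}\\
\sum_i|\nabla_iW|^2&\lesssim D+R^2\log R,\label{L2}\\
\Big|\sum_i\Delta_iW-2\pi\rho^2\int\vartheta_R\Big|&\lesssim R .\label{L3}
\end{align}
\end{prop}

\begin{proof}
\textbf{The commutator.} Let $\Gamma=(1-P)(\vartheta_R\sE)$. Then $\Gamma=\frac{\mathrm i}{2\pi}K_\T*q$, where $q=\curl(\vartheta_R\sE)$ and multiplication by $\mathrm i$ is rotation by a right angle. Since $\curl\sE=0$, we have $|q|\lesssim R^{-1}|\sE|\mathbf 1_{B_{2R}}$. Thus
\[
\int q=0,\qquad\|q\|_2\lesssim1,\qquad\|q\|_1\lesssim R .
\]
Put $\ell=R^{1/3}$. Splitting $K_\T=\vartheta_\ell K_\T+(1-\vartheta_\ell)K_\T$ gives $\Gamma=\Gamma_{\rm near}+\Gamma_{\rm far}$. The first part is supported in $B_{3R}$, and $\|\Gamma_{\rm near}\|_2\lesssim\ell$ by Young's inequality.

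Let $v=\eta*\Gamma_{\rm far}$. On $B_{8R}$ we use Cauchy--Schwarz, and elsewhere we use $\int q=0$. This gives
\begin{equation}\label{vbounds}
\begin{aligned}
&|v|\lesssim\sqrt{\log R},&&|\nabla v|\lesssim\ell^{-1}&&\text{on }B_{8R},\\
&|v|\lesssim R^2|z|^{-2},&&|\nabla v|\lesssim R^2|z|^{-3}&&\text{elsewhere}.
\end{aligned}
\end{equation}

\textbf{The gradient.} By \eqref{dE},
\begin{align*}
-\nabla_iW={}&-\frac12\nabla\vartheta_R(x_i)U_i-\frac12\sum_{j\ne i}\big(\vartheta_R(x_i)+\vartheta_R(x_j)\big)\nabla\sg(x_i-x_j)\\
&+\eta*(\vartheta_R\sE-\Gamma)(x_i).
\end{align*}
Thus $-\nabla_iW=\vartheta_R(x_i)F_i+r_i-v(x_i)$. The remainder $r_i$ vanishes unless $x_i\in B_{3R}$, and for $x_i\in\square$,
\[
|r_i|\lesssim R^{-1}(U_i+m_\square)+|\eta*\Gamma_{\rm near}(x_i)| .
\]
Each cell in $B_{4R}$ contains $O(R)$ particles. With Lemma \ref{pairs}, this gives
\[
\sum_i|r_i|^2\lesssim R\log R+\frac DR+R\ell^2\lesssim R^{5/3}+\frac DR .
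\]
Together with \eqref{vbounds}, this proves \eqref{L2}. It also gives $|\sum_ir_i\cdot F_i|\lesssim R^{-1/6}(R^2+D)$.

For the remaining term, apply Lemma \ref{stress} and sum \eqref{vbounds} over dyadic annuli:
\[
\sum_iv(x_i)\cdot F_i=\rho\int\Gamma_{\rm far}\cdot(\eta*\sE)+O(R^2/\ell+R).
\]
Now $\Gamma$ is orthogonal to the curl-free field $\eta*\sE$. So the last integral equals $-\int\Gamma_{\rm near}\cdot(\eta*\sE)=O(\ell R)$. This proves \eqref{L1}.

\textbf{The Laplacian.} Let $\zeta=\eta*\eta$, so that $\Delta\sg=2\pi\zeta$ away from the origin. The pair part of $W$ contributes
\[
2\pi\sum_{i\ne j}\vartheta_R(x_i)\zeta(x_i-x_j)+O(1).
\]
Indeed, the terms containing $\Delta\vartheta_R$ carry a factor $R^{-2}$, and so do the terms containing $\nabla\vartheta_R$ after symmetrising in $i,j$.

We have $\Delta_i\sE=2\pi\nabla\eta(\cdot-x_i)$. So $\Delta_i$ of the field part of $W$ is
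\[
\int\vartheta_R\,\sE\cdot\nabla\eta(\cdot-x_i)+2\pi\sum_{e\in\{1,\mathrm i\}}\int\vartheta_R\,\big|P(e\,\eta(\cdot-x_i))\big|^2 .
\]
The first term vanishes unless $x_i\in B_{3R}$. Integrating by parts, it equals
\[
-2\pi\vartheta_R(x_i)\Big(\sum_j\zeta(x_i-x_j)-\rho\Big)+O(m_\square/R).
\]
For the second, Parseval's identity gives $\sum_e\|P(e\eta)\|_2^2=\zeta(0)+L^{-2}$. By the decay of $P(e\eta)$, the second term is $2\pi\vartheta_R(x_i)\zeta(0)+O(1/R)$ for $x_i\in B_{4R}$, and $O(R^2|x_i|^{-4})$ otherwise.

On summing over $i$, all terms containing $\zeta$ cancel, leaving $2\pi\rho\sum_i\vartheta_R(x_i)+O(R)$. Finally,
\[
\sum_i\vartheta_R(x_i)=\int\vartheta_R\,(\eta*X)+O(R)=\rho\int\vartheta_R+O(R).
\]
This proves \eqref{L3}.
\end{proof}

\section{The ISDE}\label{S3}

Fix $X\in\mathcal X$ with field $E$. In this section constants may depend on $X$, $\beta$ and the time horizon $T$.

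\subsection{Approximation of the initial condition}

\begin{lem}\label{initial}
Let $Q_L$ be the square of side $L$ centred at the origin, and $X^L=X\cap Q_{L-2}$. Along some sequence $L\to\infty$, we have $\rho\to1/\pi$, and $c_0$ in \eqref{torusE} can be chosen so that:
\begin{enumerate}
\item the periodic field $E^L$ of $X^L$ satisfies $E^L-E\to0$ locally uniformly;
\item $W^L[\vartheta_r]\lesssim r^2$ for all $r\ge1$, uniformly in $L$.
\end{enumerate}
\end{lem}

\begin{proof}
By the pigeonhole principle, there are arbitrarily large $L$ for which the integral of $|\sE|^2$ over the $50$-neighbourhood of $\partial Q_L$ is $O(L)$. Take a cutoff $\chi$ with bounded gradient, equal to $1$ on $Q_{L-4}$ and supported in $Q_{L-2}$. On $Q_L$,
\[
\eta*X^L-\frac1\pi=\frac1{2\pi}\dv(\chi\sE)+\sigma,
\]
where $\sigma$ is supported in $Q_L\setminus Q_{L-4}$ and $\|\sigma\|_2^2\lesssim L$. In particular $\rho-1/\pi=O(1/L)$.

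For periodic $u$ of mean zero, the trace and Poincar\'e inequalities give
\[
\int_{Q_L\setminus Q_{L-4}}u^2\lesssim L\|\nabla u\|_2^2 .
\]
Hence $|\int\sigma u|\lesssim L\|\nabla u\|_2$. By duality, the version of $\sE^L$ with mean zero has $L^2$ norm $O(L)$.

In the interior, $E^L-E$ is curl-free and has constant divergence, so its components are harmonic. It follows that on $Q_{L/2}$ it is $O(1)$, with gradient $O(1/L)$. Adjust $c_0$ by a bounded amount so that it vanishes at the origin. Both claims follow, because periodisation creates no new pairs at distance less than $1$.
\end{proof}

\subsection{Uniform bounds}

Run the finite systems from these initial conditions. We omit the superscript $L$.

\begin{prop}\label{uniform}
For all sufficiently large dyadic $R_0$, the following hold for all $t\le T$, with probability at least $1-CR_0^{-1/2}$, uniformly in $L$.

\textup{(a)} For dyadic $R\in[R_0,L/100]$, and for $R=L$,
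\[
W_t[\vartheta_R]+\frac\beta2\int_0^t\sum_i\vartheta_R(x_i)|F_i|^2\dd s\le W_0[\vartheta_R]+\pi\rho^2t\int\vartheta_R+CR^{11/6}.
\]

\textup{(b)} For $R_0\le r\le L/200$ and $|z|\le\sqrt r$,
\[
|\eta_r*E_t(z)|\le|\eta_r*E_0(0)|+Cr^{-1/2}.
\]
\end{prop}

\begin{proof}
Choose $A$ so that the first two terms on the right of (a) add up to at most $AR^2/2$. Let $\tau$ be the first time at which the left side reaches $AR^2$ for one of the listed scales. Before $\tau$, condition \eqref{HR} holds at each scale $R\geq R_0$, with $\mathfrak m$ a fixed multiple of $A$. Also $\int_0^{\tau\wedge T}D\,\dd t\lesssim R^2$.

Apply It\^o's formula and Proposition \ref{local}, or \eqref{global} when $R=L$. This gives (a) up to time $\tau$, apart from a martingale with bracket $O(R^2\log R)$. By Doob's inequality, that martingale exceeds $R^{11/6}$ with probability $O(1/R)$. These probabilities sum to $O(1/R_0)$. If $R_0$ is so large that $CR^{11/6}<AR^2/2$ for $R\geq R_0$, then $\tau>T$ outside this exceptional event. This proves (a).

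For (b), fix a unit vector $e$ and let $Y=e\cdot(\eta_r*E)(0)$. As in \eqref{dE}, $\nabla_iY=-2\pi v(x_i)$ with $v=P(e\eta_r)$. Before $\tau$, Lemma \ref{stress} gives
\[
\sum_iv(x_i)\cdot F_i=\rho\,e\cdot(\eta_r*\sE)(0)+O(1/r)=\rho Y+O(1/r).
\]
The second equality follows from \eqref{pv}: $k_1$ is odd and compactly supported, so $|\eta_r*k_1|\lesssim r^{-3}$. We also have $\sum_i|\nabla v(x_i)|\lesssim1/r$ and $\sum_i|v(x_i)|^2\lesssim r^{-2}$. Hence
\[
\dd Y=-\pi\beta\rho Y\dd t+O(1/r)\dd t+\dd M,\qquad\langle M\rangle_{T\wedge\tau}\lesssim r^{-2}.
\]
The martingale exceeds $r^{-1/2}$ with probability $O(1/r)$. A union bound over perfect squares $r\ge R_0$ gives (b) for such $r$ and $z=0$. The general case follows because the derivatives of $\eta_r*E(z)$ in $r$ and $z$ are $O(1/r)$ for $|z|\le r$.
\end{proof}

The next lemma prevents particles from arriving from infinity. It applies both on $\T$ and to \eqref{ISDE}.

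\begin{lem}\label{confine}
Suppose that
\[
\int_0^T\sum_{x_j\in B_R}|F_j|^2\dd t\le AR^2\ \text{ for all }R\ge R_0,\qquad\sup_{t\le T}|w_i|\le(R_0+|x_i(0)|)^{1/2}.
\]
If $R_0$ is large in terms of $A,\beta,T$, then for $t\le T$ the ratio $(R_0+|x_i(t)|)/(R_0+|x_i(0)|)$ lies between two positive constants depending only on $A,\beta,T$.
\end{lem}

\begin{proof}
Let $u=R_0+|x_i|$ and $R\ge\max(R_0,4\sqrt{u(0)})$. For $u$ to cross $[R,2R]$, the drift must move the particle by at least $R/2$. By Cauchy--Schwarz this takes time at least $1/(4\beta^2A)$. So at most $m=\lceil4\beta^2AT\rceil$ such dyadic intervals can be crossed. If $R_0$ is large, then $2^{-m-1}u(0)\ge4\sqrt{u(0)}$, and the argument applies to all the intervals concerned.
\end{proof}

Since $X(B_r)\lesssim r^2$, the hypothesis on $w_i$ holds for all $i$ simultaneously with probability tending to one as $R_0\to\infty$.

\subsection{Proof of Theorem \ref{T1}}

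Label the points of $X$. For each $T\in\mathbb N$, consider the smallest $R_0$ for which the conclusions of Proposition \ref{uniform} and Lemma \ref{confine} hold for the system of size $L$. These random variables are tight in $L$. Given this $R_0$, each particle stays in a fixed disc and has bounded $\int_0^T|F_i|^2\dd t$. So the paths are tight as well. By the Skorokhod representation theorem, we may assume that along a subsequence all the paths, the Brownian motions and the variables $R_0$ converge almost surely.

By Lemma \ref{confine}, only finitely many labels, independent of $L$, visit a given disc before time $T$. By (a), their mutual distances in that disc are bounded below. Hence, for fixed $r$, the sums $\sum_{j\ne i}k_r(x_i-x_j)$ converge uniformly on $[0,T]$.

By (b) and Lemma \ref{initial}, for every bounded set $B$,
\[
\lim_{r\to\infty}\ \limsup_{L\to\infty}\ \sup_{t\le T,\ z\in B}|\eta_r*E^L_t(z)|=0 .
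\]
Together with \eqref{pv}, this shows that the principal value of the limiting configuration exists, uniformly in $t\le T$, and defines a field $E_t$. It also shows that $\sE^L_t\to\sE_t$ locally and $F_i^L\to F_i$, both uniformly in $t\le T$.

The limit therefore solves \eqref{ISDE}, and the $w_i$ are independent Brownian motions in the joint filtration. Inequality (a) passes to the limit with $\pi\rho^2=1/\pi$. It gives $X_t\in\mathcal X$ and \eqref{diss}. \qed

\section{The Ginibre process via the lowest Landau level}\label{S4}

\subsection{Preliminaries}

On $L^2(\C)$ let $\mathsf a=\partial_{\bar z}+z/2$. Then $[\mathsf a,\mathsf a^*]=1$. The kernel of $\mathsf a$ is the \emph{lowest Landau level}. It has the orthonormal basis $u_k=z^ke^{-|z|^2/2}/\sqrt{\pi k!}$, and the projection onto it is $\Pi$. Since $\mathsf a^*\mathsf a$ has integer spectrum,
\begin{equation}\label{gap}
\Pi^\perp:=1-\Pi\le\mathsf a^*\mathsf a .
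\end{equation}
The magnetic translations $u^y(z)=e^{\mathrm i\,\mathrm{Im}(z\bar y)}u(z-y)$ commute with $\mathsf a$. For a unit vector $u$, the orthogonality relations for the Heisenberg group \cite[Chapter 1]{Folland} give
\begin{equation}\label{orth}
\int|u^y\rangle\langle u^y|\,\dd y=\pi\Pi\ \text{ if }\Pi u=u,\qquad
\int|u^y\rangle\langle u^y|\,\dd y\le\pi\Pi^\perp\ \text{ if }\Pi u=0 .
\end{equation}

A mixture of antisymmetric wave functions is a state on the fermionic Fock space over $L^2(\C)$. Its one-particle density matrix $\gamma$ is defined by letting $\langle u,\gamma u\rangle$ be the expectation of the occupation number $\mathsf n(u)$. The exclusion principle says that $0\le\gamma\le1$.

\subsection{A stability estimate}

\begin{prop}\label{pauli}
Let $X$ be a translation-covariant point process of intensity $1/\pi$, and let $\mathcal G$ be a $\sigma$-field preserved by the translations. Suppose that for every disc $B$, the law of $X\cap B$ given $\mathcal G$ is a mixture of densities $|\psi|^2$, with $\psi\in L^2(B^n)$ antisymmetric. Suppose also that
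\[
\E\sum_{i=1}^n\|\mathsf a_i\psi\|^2_{L^2(B^n)}\le\varepsilon\,\E X(B),
\]
where $\mathsf a_i$ acts on the $i$-th variable and $\E$ includes the mixture. Then the total variation distance $\mathsf d_r$ between the restrictions to $B_r$ of $\Law(X\mid\mathcal G)$ and $\Gin$ satisfies
\[
\mathbb P(\mathsf d_r>\delta)\le C\big(r^2+\log(2/\delta)\big)\delta^{-2}\varepsilon,\qquad0<\delta\le1 .
\]
In particular, $\E\,\mathsf d_r^3\le C(1+r^2)\varepsilon$.
\end{prop}

\begin{proof}
\textbf{The lowest level is almost full.} Take $B=B_R$; below, $o(1)$ refers to $R\to\infty$. Let $\gamma$ be the one-particle density matrix of the mixture, given $\mathcal G$. Choose $0\le\chi\le1$, compactly supported in $B$, equal to $1$ on $B_{R-\sqrt R}$, with $|\nabla\chi|\lesssim R^{-1/2}$. Put $\tilde\gamma=\chi\gamma\chi$. Then $0\le\tilde\gamma\le1$ and $\E\Tr\tilde\gamma=(1-o(1))|B|/\pi$.

We have $\mathsf a\chi=\chi\mathsf a+\partial_{\bar z}\chi$ and $\int|\nabla\chi|^2=o(|B|)$. So \eqref{gap} and the hypothesis give
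\begin{equation}\label{exc}
\E\Tr(\Pi^\perp\tilde\gamma)\le(\varepsilon+o(1))\frac{|B|}\pi,\qquad\E\Tr(\Pi\tilde\gamma)\ge(1-\varepsilon-o(1))\frac{|B|}\pi .
\end{equation}
Write $\operatorname{av}$ for the average over $y\in B$. For fixed $u\in L^2(\C)$, both $|B|^{-1}\int_{y\notin B}\|\mathbf 1_Bu^y\|^2\dd y$ and $\operatorname{av}\|(1-\chi)u^y\|$ tend to zero. Hence \eqref{orth} and \eqref{exc} give, for unit vectors with $\Pi u=u$ and $\Pi v=0$,
\begin{equation}\label{modes}
\operatorname{av}\E\langle u^y,(1-\gamma)u^y\rangle\le\varepsilon+o(1),\qquad\operatorname{av}\E\langle v^y,\gamma v^y\rangle\le\varepsilon+o(1).
\end{equation}

\textbf{Excitations near a disc.} Let $A=B_r$. Put $\lambda_k=\|\mathbf 1_Au_k\|^2$ and $e_k=\mathbf 1_Au_k/\sqrt{\lambda_k}$, and let $v_k$ be $\Pi^\perp e_k$ normalised. By rotational symmetry, $\Pi e_k=\sqrt{\lambda_k}\,u_k$, and the $u_k,v_k$ form an orthonormal system.

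Fix $M$, and let $H$ be the orthogonal complement of $e_0,\dots,e_{M-1}$ in $L^2(A)$. The orthogonal sum
\[
V=\operatorname{span}(u_k,v_k:k<M)\oplus H
\]
contains $L^2(A)$. On the Fock space over $V$, consider
\[
\mathcal N=\sum_{k<M}\big(1-\mathsf n(u_k)+\mathsf n(v_k)\big)+\mathsf n(H),
\]
where $\mathsf n(H)$ counts the particles in $H$. This operator has non-negative integer spectrum, and its kernel is spanned by $\Omega=u_0\wedge\dots\wedge u_{M-1}$. So a state in which $\mathcal N$ has expectation $x$ has weight at least $1-x$ on $\Omega$. It is therefore within trace distance $\sqrt x$ of $\Omega$, and the same bound holds for the total variation distance between the laws of the points in $A$.

Under $\Omega$, these points are determinantal with kernel $\sum_{k<M}\lambda_k|e_k\rangle\langle e_k|$. Under $\Gin$ the kernel is the full sum. By the Bernoulli representation \cite[Theorem 7]{HKPV}, the two laws differ by at most $\epsilon_M=\sum_{k\ge M}\lambda_k$. Since $\lambda_k$ is the probability that a Poisson variable of mean $r^2$ exceeds $k$, we have $\epsilon_M\le e^{2r^2-M}$.

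\textbf{Conclusion.} Translate this construction by $y$, with $A+y\subset\{\chi=1\}$. Use the inequality $\tilde\gamma\le2\Pi+2\Pi^\perp\tilde\gamma\Pi^\perp$ to bound the expectation of $\mathsf n(H)$. Then the expectation of $\mathcal N$ is at most $Z_y+2\epsilon_M$, where
\[
Z_y=\sum_{k<M}\big(\langle u_k^y,(1-\gamma)u_k^y\rangle+\langle v_k^y,\gamma v_k^y\rangle\big)+2\Tr(\mathbf 1_{A+y}\Pi^\perp\tilde\gamma\Pi^\perp).
\]
By \eqref{exc} and \eqref{modes}, $\operatorname{av}\E Z_y\le2(M+r^2)\varepsilon+o(1)$.

The total variation distance in $A+y$ has the same law as $\mathsf d_r$, and it is at most $\sqrt{Z_y+2\epsilon_M}+\epsilon_M$. Take $M=\lceil2r^2+\log(16/\delta^2)\rceil$. Then this distance can exceed $\delta$ only if $Z_y>\delta^2/2$. Apply Markov's inequality, average over $y$, and let $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T4}}

Write $u=\mathrm{Re}\,h$ with $h$ holomorphic on $B$. The conditional density is $|\psi|^2$, where $\psi$ is a multiple of
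\begin{equation}\label{Psi}
\Psi=\prod_{i<j}(x_i-x_j)\prod_ie^{h(x_i)-|x_i|^2/2}.
\end{equation}
This function is antisymmetric, and $\mathsf a_i\Psi=0$ on $B^n$. Apply Proposition \ref{pauli} with $\varepsilon=0$ and $\mathcal G$ trivial. \qed

\section{Convergence to equilibrium}\label{S5}

\subsection{The constant mode}

Consider a homogeneous solution. Taking expectations in the equation for $\dv\sE_t$ shows that its intensity is $1/\pi$. By stationarity, $\E^0$ may be computed using the positions at any time.

By the ergodic theorem, for a.e.\ $t$ the field $\eta_r*E_t$ converges to a constant vector $c(t)$, which is a translation-invariant random variable. By \eqref{pv},
\begin{equation}\label{cmode}
F_i=\lim_{r\to\infty}\sum_{j\ne i}k_r(x_i-x_j)+c(t).
\end{equation}

\begin{lem}\label{enlarge}
The $w_i$ remain independent Brownian motions if the whole function $c(\cdot)$ is adjoined to $\F_0$.
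\end{lem}

\begin{proof}
Let $w_1,\dots,w_k$ drive the $k$ particles initially closest to the origin. For $s<t$ and $\xi_j\in\mathbb R^2$, put
\[
M=\exp\sum_{j\le k}\Big(\mathrm i\,\xi_j\cdot(w_j(t)-w_j(s))+\tfrac12|\xi_j|^2(t-s)\Big)-1 .
\]
Let $G$ be bounded and $\F_s$-measurable. Given $\F_s$, two translates of $GM$ are centred, and they are independent if they involve disjoint sets of particles. This happens with probability tending to one as the translations move apart. So the average of $(GM)\circ\theta_y$ over a large disc tends to $0$ in $L^2$. Hence $\E[ZGM]=0$ for every bounded invariant $Z$, which proves the lemma.
\end{proof}

We make this enlargement from now on. By Jensen's inequality, it suffices to prove Theorem \ref{T3} for the enlarged filtration.

\subsection{Entropy production}

Call $\varphi(t,x,Z,\omega)=\phi(t,x)\Phi(Z,\omega)$ a \emph{test field} if:
\begin{itemize}
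\item $\phi$ is a smooth vector field, compactly supported in $[1,\infty)\times\C$;
\item $\Phi$ is bounded and measurable, depends on the configuration $Z$ only through a bounded set, and is $\F_0$-measurable in $\omega$.
\end{itemize}

\begin{prop}\label{entropy}
Let $\beta>0$. There is a covariant vector $s_i(t)$, depending only on $t$, $x_i(t)$, $X_t$ and $\F_0$, such that for a.e.\ $t\geq1$ and all test fields,
\begin{equation}\label{IBP}
\E\sum_i\big[\varphi\cdot s_i+\dv_x\varphi\big](t,x_i,X_t\setminus x_i)=0 .
\end{equation}
Moreover, $I(t)=\E^0|s-\beta F|^2$ satisfies $\int_1^\infty I(t)\,\dd t\le C$. The constant depends only on $\beta$, $\kappa$ and $\sup_{t\le1}\E X_t(B_1)^2$.
\end{prop}

\begin{proof}
\textbf{Step 1: the entropy of a finite group.} Fix $T>1$. Let $\Lambda$ consist of the $n$ particles that start in $[0,R]^2$, listed in uniformly random order. Given $\F_0$, their positions form an It\^o process in $\C^n$ whose drift has finite energy. Let $p_t$ be its density, and put $S(t)=-\int p_t\log p_t$ and $s^\Lambda=\nabla\log p_t$.

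We use the following standard fact. For such a process, if the initial second moment and $S(1)$ are finite, then $p_t\in W^{1,1}$ for a.e.\ $t\geq1$, its Fisher information is integrable on $[1,T]$, and
\begin{equation}\label{deBruijn}
2\big(S(T)-S(1)\big)=\E\Big[\int_1^T\sum_{i\in\Lambda}\big(|s_i^\Lambda|^2-\beta F_i\cdot s_i^\Lambda\big)\dd t\ \Big|\ \F_0\Big].
\end{equation}
See \cite[Theorem 7.4.1]{BKRS} for the integrability and \cite[Chapter 10]{AGS} for the chain rule.

Let $\mathsf p$ be the standard Gaussian density. Without the drift, the density at time $1$ would be at most $\frac1{n!}\prod_i\sum_{j\in\Lambda}\mathsf p(x_i-x_j(0))$. Girsanov's entropy bound and $\log u\le u$ therefore give
\begin{align*}
-\E S(1)&\le\frac{\beta^2}8\E\int_0^1\sum_{i\in\Lambda}|F_i|^2\dd t-\E\log n!+\E\sum_{i,j\in\Lambda}\mathsf p\big(x_i(1)-x_j(0)\big)\\
&\le CR^2-\E\log n! .
\end{align*}
In the other direction, comparison with a product Gaussian law gives
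\[
\E S(T)\le\E\,n\log(\pi R^2)+R^{-2}\,\E\sum_{i\in\Lambda}|x_i(T)|^2\le\E\,n\log(\pi R^2)+CR^2
\]
once $R$ is large in terms of $T$. Finally, $n\log(\pi R^2)-\log n!\le\pi R^2$. So the expectation of \eqref{deBruijn} is at most $CR^2$ for large $R$, with $C$ independent of $T$. By Young's inequality and \eqref{hom}, it also follows that $\E\int_1^T\sum_{i\in\Lambda}|s_i^\Lambda|^2\dd t=O(R^2)$.

\textbf{Step 2: infinite volume.} To a test field associate the covariant field
\[
\bar\varphi_i=\int\varphi\big(t,x_i+y,(X_t\setminus x_i)+y,\theta_y\omega\big)\,\dd y .
\]
It is bounded and smooth in $x_i$, and it depends only on the particles within a bounded distance of $x_i$. Its divergence in $x_i$ is $\overline{\dv\varphi}_i$.

If $\bar\varphi_i$ is computed from the particles of $\Lambda$ alone, we can integrate by parts against $p_t$. The expected proportion of $i\in\Lambda$ for which this changes $\bar\varphi_i$ or its divergence tends to zero as $R\to\infty$. Hence
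\begin{equation}\label{weaklim}
\frac\pi{R^2}\,\E\int_1^T\sum_{i\in\Lambda}\bar\varphi_i\cdot s_i^\Lambda\,\dd t\longrightarrow-\int_1^T\E^0\,\overline{\dv\varphi}\,\dd t .
\end{equation}
Let $\mathcal H$ be the closed span of the fields $\bar\varphi$ in $L^2(\dd t\otimes\mathbb P^0)$ on $[1,T]$. By Step 1, the right side of \eqref{weaklim} extends to a bounded linear functional on $\mathcal H$. Let $s\in\mathcal H$ represent it. The vectors obtained for different $T$ are consistent. Campbell's formula turns the defining property of $s$ into \eqref{IBP}. Moreover,
\[
\int_1^T\E^0|s|^2\dd t\le\liminf_{R\to\infty}\frac\pi{R^2}\,\E\int_1^T\sum_{i\in\Lambda}|s_i^\Lambda|^2\dd t .
\]

Take $\Phi$ continuous in $Z$, and let $\phi$ concentrate at $x=0$. This shows that $\mathcal H$ contains every square-integrable function of $t$, $c(\cdot)$ and the configuration seen from the particle. By \eqref{cmode} it contains $F$. So we may approximate $F$ in $L^2$ by test fields and pass to the limit in Step 1:
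\begin{equation}\label{entineq}
\int_1^T\big(\E^0|s|^2-\beta\,\E^0[F\cdot s]\big)\dd t\le C .
\end{equation}

\textbf{Step 3: conditional densities.} For a.e.\ $t$ we argue as follows. Fix a disc $B$, and condition on $\F_0$, on $X_t\setminus B$ and on $n=X_t(B)$. By a monotone class argument, \eqref{IBP} holds for all bounded measurable $\Phi$. Thus the symmetrised conditional law $q$ on $B^n$ satisfies $\nabla_iq=s_iq$ in the sense of distributions. It is therefore a density, and $\sqrt q\in H^1(B^n)$.

By \eqref{cmode}, for $x_i\in B$,
\begin{equation}\label{Floc}
F_i=\sum_{j\le n,\ j\ne i}K(x_i-x_j)-x_i+\nabla\,\mathrm{Re}\,h(x_i),
\end{equation}
where $h$ is holomorphic on $B$ and is determined by the conditioning. In particular, $\dv_1F_1=-2$ away from the other particles.

For $\chi\in C_c^\infty(B)$, integration by parts in $x_1$ gives
\[
\int\chi(x_1)\,F_1\cdot s_1\,q=2\int\chi(x_1)\,q-\int F_1\cdot\nabla\chi(x_1)\,q .
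\]
To justify this, cut out discs of radius $\epsilon$ around $x_2,\dots,x_n$. For fixed $x_2,\dots,x_n$, the error is bounded by a multiple of the integral of $q|F_1|^2$ over the doubled discs, which tends to zero.

Sum over the particles and take expectations. The last term becomes a multiple of $\E^0[F]\cdot\int\nabla\chi=0$. Hence
\begin{equation}\label{Fs}
\E^0[F\cdot s]=2,\qquad I(t)=\E^0|s|^2+\beta^2\E^0|F|^2-4\beta .
\end{equation}

\textbf{Step 4: conclusion.} By \eqref{entineq} and \eqref{Fs},
\[
\int_1^T\E^0|s|^2\dd t\le2\beta(T-1)+C .
\]
By \eqref{hom}, $\beta^2\int_1^T\E^0|F|^2\dd t\le2\beta(T+\kappa)$. Insert both bounds in \eqref{Fs}. The terms linear in $T$ cancel.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Let $\beta=2$. Take $q$ and $h$ as in Step 3 above, and $\Psi$ as in \eqref{Psi}. By \eqref{Floc}, $\nabla_i\log|\Psi|=F_i$. Define
\[
\psi=\sqrt q\ \Psi/|\Psi| .
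\]
This function is antisymmetric and $|\psi|^2=q$. By the Cauchy--Riemann equations, the phase of $\Psi$ has gradient of modulus $|F_i+x_i|$ in $x_i$. This is square-integrable against $q$. Points are removable for $H^1$ in the plane, so $\psi\in H^1(B^n)$.

Since $\mathsf a_i\Psi=0$ and $\sqrt q/|\Psi|$ is real,
\[
|\mathsf a_i\psi|^2=|\Psi|^2\,\Big|\partial_{\bar x_i}\frac{\sqrt q}{|\Psi|}\Big|^2=\frac14\big|\nabla_i\sqrt q-\sqrt q\,F_i\big|^2=\frac q{16}\,|s_i-2F_i|^2 .
\]
So Proposition \ref{pauli} applies with $\mathcal G=\F_0$ and $\varepsilon=I(t)/16$. It gives $\E\,\mathsf d_r(t)^3\le C(1+r^2)I(t)$ for a.e.\ $t\ge1$. Proposition \ref{entropy} now yields the integral bound.

For the convergence, let $f\ge0$ be smooth and compactly supported. Put $\Phi(X)=\exp(-\sum_{x\in X}f(x))$ and
\[
m(t)=\E\big|\E[\Phi(X_t)\mid\F_0]-\Gin(\Phi)\big| .
\]
We have just shown that $m^3$ is integrable. By \eqref{Fs}, $4\,\E^0|F|^2\le I+8$, so $\E^0|F|^2$ has uniformly bounded integrals over unit intervals. Hence, for $1\le t\le t'\le t+1$, Campbell's formula gives
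\[
|m(t')-m(t)|\le\pi^{-1}\|\nabla f\|_1\,\E^0|x(t')-x(t)|\lesssim\sqrt{t'-t}.
\]
Thus $m$ is uniformly continuous, and $m(t)\to0$. Countably many such $\Phi$ determine weak convergence, which completes the proof. \qed

\subsection{Proofs of Theorem \ref{T2} and Corollary \ref{Cor}}

We regard a solution as a pair. The first component is the point process of starting points, each marked by the increments of $x_i$ and by $w_i$. The second is the field $\sE$, viewed in $H^{-1}_{\rm loc}(\mathbb R_+\times\C)$.

Let $\mathsf P$ be the law of a dissipative solution, and $\mathsf P_y$ its translate by $-y$. For dyadic $R$, choose $y$ with density proportional to $\vartheta_R$, and then sample $\omega$ from $\mathsf P_y$.

\begin{lem}\label{average}
The laws of $(\mathsf P_y,\omega)$ are tight. Any limit point $(\mathsf Q,\omega)$ as $R\to\infty$ is a homogeneous solution with $\F_0=\sigma(\mathsf Q)$, and the conditional law of $\omega$ given $\F_0$ is $\mathsf Q$. The constants in \eqref{hom} depend only on $\kappa$ and $T$. For each $t$ and each $\Phi$ as in Theorem \ref{T2}, $\mathsf P_y[\Phi(X_t)]$ converges in law to $\mathsf Q[\Phi(X_t)]$.
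\end{lem}

\begin{proof}
Fix $T$. By \eqref{diss} and Lemma \ref{confine}, the following hold with probability tending to one. Only particles starting in $B_{CR}$ visit $B_{4R}$ before time $T$. These particles satisfy
\[
\sum_i\Big(1+\sup_{t\le T}|w_i|^2+\int_0^T|F_i|^2\dd t\Big)\le CR^2 .
\]
Finally, $\sup_{t\le T}W_t[\vartheta_{4R}]\le CR^2$.

Averaging over $y$ shows that the number of particles starting near $y$, their drift energies, and the local energy near $y$ are tight. This gives tightness of $\omega$, and hence of its conditional law $\mathsf P_y$.

On the same event, only $O(R^2/r^2)$ of these particles move by more than $r$. So, at any fixed time, a particle starting farther than $r$ from $y$ lies in a given bounded neighbourhood of $y$ with probability $O(r^{-2})+o(1)$. Therefore $X_t$ converges jointly with $\omega$. This proves the last assertion and shows that the limiting field is a field of $X_t$.

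The limit is translation invariant, because $\vartheta_R/\int\vartheta_R$ is asymptotically so. The bounds \eqref{hom} follow from \eqref{diss} by lower semicontinuity and Fatou's lemma, applied to truncations. The Brownian property is expressed by expectations of bounded continuous functionals, so it is preserved.

It remains to pass to the limit in the equation. Using a Skorokhod representation, we may assume that the paths converge locally uniformly, that $\sE$ converges weakly in $L^2_{\rm loc}$, and that each $F_i$ is bounded in $L^2(\dd t)$. Then $\int\eta*\sE(x_i)\dd t$ converges. The limiting pair energy is finite for a.e.\ $t$, so the first term of \eqref{force} converges in measure with respect to $\dd t$. That term is bounded in $L^2(\dd t)$, so its time integral converges too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The integrand is non-negative and $\vartheta_R\ge\mathbf 1_{B_R}$. So it suffices to bound the averages against $\vartheta_R/\int\vartheta_R$ along dyadic $R$. Let $\Phi$ depend only on the points in $B_r$. By Lemma \ref{average} and bounded convergence, every limit point of these averages is of the form
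\[
\int_0^T\E\big|\mathsf Q[\Phi(X_t)]-\Gin(\Phi)\big|^3\dd t\le8\|\Phi\|_\infty^3\int_0^\infty\E\,\mathsf d_r(t)^3\dd t .
\]
By Theorem \ref{T3}, this is bounded independently of $T$ and of the limit point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
A periodic $X$ belongs to $\mathcal X$, its field being the periodic field of mean zero. Theorem \ref{T1} and Lemma \ref{average} give a homogeneous solution with $X_0=X-U$, where $U$ is $\F_0$-measurable and lies in a fixed fundamental cell.

Enlarge $\F_0$ as in Lemma \ref{enlarge}, and put $b(t)=\frac\beta2\int_0^tc(s)\,\dd s$. By \eqref{cmode}, the paths $x_i(t)-b(t)+U$ solve \eqref{ISDE} starting from $X$.

The vector $b(t)$ is translation invariant and $\F_0$-measurable. So the random measures $\Law(X_t-b(t)\mid\F_0)$ and $\Law(X_t\mid\F_0)$ have the same distribution. By Theorem \ref{T3}, both converge to $\Gin$ in probability. The same holds after the bounded $\F_0$-measurable shift $U$, since $\Gin$ is translation invariant. Taking expectations completes the proof.
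\end{proof}

\end{document}
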